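\documentclass[12pt]{amsart}
\usepackage{amsfonts, amssymb, mathrsfs}
\usepackage{fullpage}
\usepackage{enumitem}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{qn}[equation]{Question}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{ex}[equation]{Example}
\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Sw}{Sw}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\FT}{FT}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Fitt}{Fitt}

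\newcommand{\BBA}{\mathbb{A}}
\newcommand{\BBC}{\mathbb{C}}
\newcommand{\BBF}{\mathbb{F}}
\newcommand{\BBG}{\mathbb{G}}
\newcommand{\BBP}{\mathbb{P}}
\newcommand{\BBQ}{\mathbb{Q}}
\newcommand{\BBZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\sG}{\mathscr{G}}
\newcommand{\Qlb}{\overline{\mathbb{Q}}_\ell}
\newcommand{\pig}{\pi^{\rm g}}
\newcommand{\tors}{{\rm tors}}
\newcommand{\ov}{\overline}

\subjclass[2020]{14F20 (11G25, 11F80, 20G25)}
\keywords{Compatible systems; torsion in \'etale cohomology; geometric monodromy; middle convolution}

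\title[Exceptional primes and torsion]
{Exceptional primes of compatible systems and torsion in \'etale cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a smooth projective variety over a finite field $\BBF_q$. A theorem of Gabber says that the $\ell$-adic cohomology of $X$ is torsion-free for almost all primes $\ell$. We make this effective. The order of the torsion in each degree divides an integer $R\le q^{10^7B^{13}}$, where $B$ bounds the total Betti numbers of $X$ and its linear sections, and the integral hard Lefschetz theorem holds at the primes not dividing $pR$, where $p$ is the characteristic. No lifting to characteristic $0$ is assumed.
We deduce this from an explicit bound on the congruences between a pure compatible system on a curve and the constant sheaf. The proof uses a Kummer twist to capture all such congruences in a single non-zero resultant.
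The same bound gives effective forms of theorems of Cadoret--Hui--Tamagawa, Drinfeld and B\"ockle--Gajda--Petersen on residual irreducibility, and on the semisimplicity and maximality of geometric monodromy.
\end{abstract}

\maketitle

\section{Introduction and main results}
\label{sec:intro}

Let $k=\BBF_q$ be a finite field of characteristic $p$ and let $X$ be a smooth projective variety over $k$. A bar over a variety denotes base change to $\ov k$. For a complex variety the $\ell$-adic cohomology groups in a given degree all come from one finitely generated abelian group, so they are torsion-free for almost all $\ell$. No such group is available in characteristic $p$. Nevertheless, Gabber \cite{gabber} proved that $H^j(\ov X,\BBZ_\ell)$ is torsion-free for all but finitely many $\ell$.

There are parallel results for local systems. Cadoret, Hui and Tamagawa \cite{CHT} showed that the geometric monodromy of a smooth proper family acts semisimply on mod $\ell$ cohomology, and is essentially a hyperspecial subgroup, for almost all $\ell$. Drinfeld \cite[App.~E]{drinfeld} and B\"ockle, Gajda and Petersen \cite{BGP} proved that an irreducible compatible system stays irreducible modulo almost all primes. See \cite{cadoret} for a treatment using ultraproducts. Each of these theorems excludes an unspecified finite set of primes, which raises two questions.

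\begin{qn}
\label{qn:torsion}
Can the torsion in $H^j(\ov X,\BBZ_\ell)$ be bounded explicitly, for all $\ell\ne p$ at once?
\end{qn}

\begin{qn}
\label{qn:systems}
Can the exceptional primes of a compatible system on a curve be bounded explicitly in terms of its rank and ramification?
\end{qn}

\noindent For $j=2$, Question~\ref{qn:torsion} concerns the N\'eron--Severi group and was answered by Kweon \cite{kweon}. Orgogozo \cite{orgogozo} proved uniformity statements in families, without explicit constants. Kweon and Venkatesh \cite{KV} gave explicit bounds in every degree for varieties that lift to characteristic $0$, using cell decompositions of the lift. We know of no earlier bound for general $X$ and $j$, nor of one for a general compatible system. In this paper we answer both questions.

To state the first result, suppose $X\subseteq\BBP^N$ is geometrically connected of dimension $d\ge 2$. Let $B$ be the largest of the total Betti numbers of $\ov X$ and of its transversal linear sections of dimensions $0,\ldots,d-1$. In particular, $B\ge \deg X$. For fixed $d$, the number $B$ is bounded by a polynomial in $\deg X$: project into $\BBP^{2d+1}$ and apply \cite{katz:betti}.

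\begin{thm}
\label{thm:gabber}
There is a positive integer $R\le q^{10^7B^{13}}$ such that the following hold for every prime $\ell\neq p$:
\begin{enumerate}[label=\rm(\roman*)]
\item the order of $H^j(\ov X,\BBZ_\ell)_\tors$ divides $R$ for all $j$;
\item if $\ell\nmid R$, then cup product with the $j^{\rm th}$ power of the hyperplane class is an isomorphism $H^{d-j}(\ov X,\BBZ_\ell)\to H^{d+j}(\ov X,\BBZ_\ell(j))$ for $0\le j\le d$.
\end{enumerate}
\end{thm}

\begin{cor}
\label{cor:small}
Torsion-freeness or the integral hard Lefschetz theorem fails for at most $10^7B^{13}\log_2q$ primes $\ell\ne p$, and both hold for some prime $\ell=O(B^{13}\log q)$. There is an algorithm which, given $X$, outputs the isomorphism types of the groups $H^j(\ov X,\BBZ_\ell)$ for all $\ell\ne p$ simultaneously.
\end{cor}

\noindent A torsion-free prime of polynomial size is the starting point of the effective gcd theorem in \cite{KV}, where it is obtained from a lift of $X$. Kweon and Venkatesh conjecture that \emph{every} prime $\ell\neq p$ beyond a bound polynomial in $\deg X$ (for fixed $N$) is torsion-free. We do not prove this. Our bound is polynomial for the number of bad primes, but exponential for their size, and it depends on $q$.

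We turn to Question~\ref{qn:systems}. Let $C$ be a smooth projective geometrically connected curve of genus $g$ over $k$, and let $U\subseteq C$ be a dense open subset whose complement has $s$ geometric points. Put $\pi=\pi_1(U)$ and $\pig=\pi_1(\ov U)$. Let $E$ be a number field and let $\cF=(\cF_\lambda)$ be an $E$-integral compatible system on $U$ of rank $n$ and weight $w$ (Definition~\ref{def:system}). The cohomology sheaves of a smooth projective family over $U$ are the basic example. We define an invariant of $\cF$ by
\[
c=c(\cF):=n(g+s+1)+\Sw(\cF),
\]
where $\Sw(\cF)$ is the sum of the Swan conductors. If $\cO$ is a discrete valuation ring and $A\cong\bigoplus_i\cO/a_i\cO$ is a finite $\cO$-module, we write $\Fitt(A)$ for the ideal generated by $\prod_ia_i$. For an algebraic integer $R$, we write $\|R\|$ for the largest absolute value of its complex conjugates. The other results of the paper all rest on the following theorem.

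\begin{thm}
\label{thm:main}
There is a non-zero $R\in\cO_E$ with
$\|R\|\le q^{10^4(w+1)n^3c^3}$
such that, for every $\lambda$ and every lattice $\Lambda$ in $\cF_\lambda$, the torsion submodule of the coinvariants $\Lambda_{\pig}$ satisfies
\[
R\in\Fitt\big((\Lambda_{\pig})_\tors\big).
\]
\end{thm}

\begin{thm}
\label{thm:residual}
There is a non-zero $R\in\cO_E$ with $\|R\|\le q^{2\cdot10^5(w+1)n^9c^3}$ such that the following hold for every $\lambda\nmid R$ and every $\cO$-lattice $\Lambda$ in $\cF_\lambda$, with reduction $\ov\Lambda$:
\begin{enumerate}[label=\rm(\roman*)]
\item the image of $\cO[\pig]$ in $\End(\Lambda)$ is a separable $\cO$-algebra; in particular, $\ov\Lambda$ is a semisimple $\pig$-module;
\item if $\pig$ (resp.\ $\pi$) acts absolutely irreducibly on $\cF_\lambda$, then it acts absolutely irreducibly on $\ov\Lambda$.
\end{enumerate}
\end{thm}

\noindent Part (ii) is an effective form, for curves, of the residual irreducibility theorems of \cite{drinfeld} and \cite{BGP}. Our proof uses neither the Langlands correspondence nor de Jong's conjecture. For a smooth projective family over $U$, part (i) together with Theorem~\ref{thm:gabber} for one fibre gives an effective form of \cite[Thm.~1.1]{CHT}.

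Finally, suppose $E=\BBQ$ and each $\cF_\ell$ has coefficients in $\BBQ_\ell$. Let $\Gamma_\ell$ be the image of $\pig$ and let $G_\ell$ be its Zariski closure, so that $G_\ell^\circ$ is semisimple. Following Larsen \cite{larsen}, let $\Gamma_\ell^{\rm sc}$ be the preimage, in the $\BBQ_\ell$-points of the simply connected cover of $G_\ell^\circ$, of the image of $\Gamma_\ell\cap G_\ell^\circ$ in the adjoint group.

\begin{thm}
\label{thm:maximal}
There are a constant $\kappa(n)$ depending only on $n$ and a positive integer $R\le q^{\kappa(n)(w+1)c^3}$ such that $\Gamma_\ell^{\rm sc}$ is a hyperspecial maximal compact subgroup whenever $\ell\nmid R$.
\end{thm}

\noindent Maximality was proved for a set of primes of density one in \cite{larsen}, and for almost all primes in \cite{CHT} and \cite{BGP}. Theorem~\ref{thm:maximal} shows that, for fixed $n$, $w$ and $c$, there are only $O(\log q)$ exceptions.

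The proof of Theorem~\ref{thm:main} follows the pattern of Gabber's argument: a constant quotient modulo $\lambda$ forces two characteristic polynomials to have a common root modulo $\lambda$. The difficulty is to find two such polynomials which are coprime in characteristic $0$. Gabber uses Deligne's gcd theorem, which depends on the special monodromy of a Lefschetz pencil. We use instead the $L$-functions of Kummer twists of $\cF$, which form a twist of Katz's middle convolution \cite{katz:rigid}. A single local monodromy element shows that this family has no invariants in a long range of tensor powers, whatever the monodromy of $\cF$ may be.

\bigskip
In Section~\ref{sec:prelim} we fix notation and recall the results we use. Kummer twists are studied in Section~\ref{sec:kummer}, and Theorems~\ref{thm:main} and \ref{thm:residual} are proved in Section~\ref{sec:proofs}. Section~\ref{sec:torsion} contains the proofs of Theorem~\ref{thm:gabber} and Corollary~\ref{cor:small}. We prove Theorem~\ref{thm:maximal} in Section~\ref{sec:maximal}.

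\section{Preliminaries}
\label{sec:prelim}

Throughout, $\ell$ is a prime different from $p$, Frobenius elements are geometric, and we identify lisse sheaves with representations of the fundamental group. We fix isomorphisms $\iota\colon\Qlb\to\BBC$ and use them to take absolute values.

\subsection{Sheaves on curves}
Let $\cV$ be a lisse $\Qlb$-sheaf of rank $n$ on $U$ and let $j\colon U\to C$ be the inclusion. For $x\in C(\ov k)$ we write $\cV(x)$ for the corresponding representation of the inertia group $I_x$, and we put
\[
a_x(\cV):=\Sw_x(\cV)+\dim\big(\cV(x)/\cV(x)^{I_x}\big),\qquad a(\cV):=\sum_xa_x(\cV).
\]
The Grothendieck--Ogg--Shafarevich formula reads
\begin{equation}
\label{eqn:GOS}
\chi_c(\ov U,\cV)=n(2-2g-s)-\Sw(\cV),\qquad \chi(\ov C,j_*\cV)=n(2-2g)-a(\cV).
\end{equation}

\begin{thm}[{\cite[1.8.9, 3.3.4, 3.4.1, 3.4.13]{deligne}}]
\label{thm:weil}
Suppose $\cV$ is $\iota$-pure of weight $w$.
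\begin{enumerate}[label=\rm(\roman*)]
\item The stalks of $j_*\cV$ have $\iota$-weights at most $w$, and $H^i_c(\ov U,\cV)$ has $\iota$-weights at most $w+i$.
\item The group $\pig$ acts semisimply on $\cV$, and the Zariski closure of its image has semisimple identity component.
\end{enumerate}
\end{thm}

\subsection{Compatible systems}

\begin{defn}
\label{def:system}
An \emph{$E$-integral compatible system} of rank $n$ and weight $w$ on $U$ is a family $\cF=(\cF_\lambda)$ of lisse $\ov E_\lambda$-sheaves of rank $n$, indexed by a non-empty set of finite places $\lambda\nmid p$ of $E$, with the following property. For each closed point $x$ of $U$, the characteristic polynomial of the Frobenius $F_x$ on $\cF_\lambda$ has coefficients in $\cO_E$ and is independent of $\lambda$, and all complex conjugates of its roots have absolute value $q^{w\deg(x)/2}$.

A \emph{lattice} in $\cF_\lambda$ is a $\pi$-stable $\cO$-lattice in a model of $\cF_\lambda$ over a finite extension of $E_\lambda$ with valuation ring $\cO$.
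\end{defn}

The $L$-function of $\cF_\lambda$ lies in $E(T)$ and is independent of $\lambda$. Its degree is $-\chi_c(\ov U,\cF_\lambda)$, so $\Sw(\cF)$ and $c(\cF)$ are independent of $\lambda$ by \eqref{eqn:GOS}.

By Theorem~\ref{thm:weil}(ii) we have a $\pi$-stable decomposition $\cF_\lambda=\cF^0_\lambda\oplus\cF'_\lambda$, where $\cF_\lambda^0$ is the space of $\pig$-invariants and $\cF'_\lambda$ is the sum of the other isotypic components.

\begin{lem}
\label{lem:split}
The family $\cF'=(\cF'_\lambda)$ is an $E$-integral compatible system of weight $w$, and $c(\cF')\le c(\cF)$.
\end{lem}

\begin{proof}
We have $H^2_c(\ov U,\cF_\lambda)=\cF^0_\lambda(-1)$, which has weight $w+2$, while $H^0_c$ and $H^1_c$ have weights at most $w+1$. So the Frobenius eigenvalues on $\cF_\lambda^0(-1)$ are the reciprocal poles of the $L$-function of weight $w+2$. This multiset is independent of $\lambda$ and stable under ${\rm Gal}(\ov E/E)$. The result follows.
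\end{proof}

\subsection{The Fourier transform}
We work over a finite field $\BBF_Q$ of characteristic $p$, with a non-trivial additive character $\psi$. For a multiplicative character $\eta$, let $\cL_\eta$ be the Kummer sheaf on $\BBG_m$. Characters are extended to $\BBF_{Q^i}$ by the trace or norm, and $\eta(0)=0$.

A \emph{Fourier sheaf} is a middle extension $\Qlb$-sheaf on $\BBA^1$ which geometrically has no subsheaf or quotient of the form $\cL_{\psi(ax)}$ with $a\in\ov k$. We write $\cA(\infty)^{<1}$ for the part of $\cA(\infty)$ with slopes less than $1$. We need the following results of Brylinski, Katz and Laumon.

\begin{thm}[{\cite[\S 2]{laumon}, \cite[\S\S 7.3, 7.4]{katz:esde}}]
\label{thm:fourier}
Let $\cA$ be a Fourier sheaf with trace function $\alpha$, and let $\cB=\FT_\psi(\cA)$.
\begin{enumerate}[label=\rm(\roman*)]
\item $\cB$ is a Fourier sheaf with trace function $y\mapsto-\sum_x\alpha(x)\psi(xy)$, and $\FT_{\ov\psi}(\cB)\cong\cA(-1)$. If $\cA$ is $\iota$-pure of weight $w$, then $\cB$ is $\iota$-pure of weight $w+1$. Geometrically, $\FT_\psi$ is additive and preserves irreducibility.
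\item If the slopes of $\cA$ at $\infty$ are at most $1$, then $\cB$ has generic rank $\sum_{x\in\BBA^1(\ov k)}a_x(\cA)$. If $\cA$ is tame at $\infty$, then $\cB$ is lisse on $\BBG_m$ and its slopes at $\infty$ are at most $1$.
\item For $\eta\ne1$, we have $\cA(0)/\cA(0)^{I_0}\cong\cL_\eta^{\oplus m}$ if and only if $\cB(\infty)^{<1}\cong\cL_{\ov\eta}^{\oplus m}$.
\item $\chi_c(\ov\BBA^1,\cB)=-\dim\cA_0$.
\end{enumerate}
\end{thm}

\section{Kummer twists and Frobenius eigenvalues}
\label{sec:kummer}

A sheaf without geometric invariants may still have a forced Frobenius eigenvalue. For instance, $q^{\deg(x)}$ is an eigenvalue of every $F_x$ on the symmetric square of the $H^1$ of an elliptic fibration. In this section we show that no eigenvalue is forced once we pass to the cohomology of suitable Kummer twists.

Let $V\subseteq\BBP^1$ be an open subset, defined over $\BBF_Q$, which contains $0$ and $\infty$. Let $\cV\ne0$ be a lisse $\Qlb$-sheaf on $V$ which is $\iota$-pure of weight $0$ and has no geometric invariants. Let $\omega$ be a character of $\BBF_Q^*$ of odd order $M>1$, and put
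\[
r:=\rk(\cV)+a(\cV).
\]
The sheaf in the next result is a twist of a middle convolution. We compute its local monodromy by the Fourier transform, as in \cite[Ch.~3]{katz:rigid}.

\begin{prop}
\label{prop:convolution}
There are an open subset $T\subseteq V\setminus\{0,\infty\}$ and a lisse sheaf $\cH$ of rank $r$ on $T$, $\iota$-pure of weight $0$, with the following properties:
\begin{enumerate}[label=\rm(\roman*)]
\item $V\setminus T$ has at most $r+2$ geometric points, and $\Sw(\cH)\le r$;
\item for $t\in T(\BBF_Q)$ we have, as $i\to\infty$,
\[
Q^{i/2}\Tr(F_t^i\mid\cH)=-\sum_{x\in V(\BBF_{Q^i})\setminus\{\infty\}}\Tr(F_x\mid\cV)\,\omega\Big(\frac xt\Big(1-\frac xt\Big)\Big)+O(1);
\]
\item $\cH^{\otimes i}$ has no non-zero geometric invariants for $0<i<M$.
\end{enumerate}
\end{prop}

\begin{proof}
We write $j_*$ for middle extension to $\BBA^1$, and define
\[
\cA:=j_*(\cV\otimes\cL_\omega),\qquad \cB:=\FT_\psi(\cA),\qquad \cB':=j_*(\cB\otimes\cL_{\ov\omega}),\qquad \cC:=\FT_{\ov\psi}(\cB').
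\]
Geometrically, $\cV$ is a direct sum of irreducible sheaves $\cV_\nu$, and the four sheaves above decompose accordingly. Fix $\nu$, and put $n_\nu=\rk(\cV_\nu)$ and $r_\nu=n_\nu+a(\cV_\nu)$. Since $\cV_\nu$ is non-constant and $\ov\BBP^1$ is simply connected, $r_\nu>n_\nu$.

As $\cV$ is lisse at $0$ and $\infty$, the local monodromy of $\cA_\nu$ at each of these points is $\cL_\omega^{\oplus n_\nu}$. In particular, $\cA_\nu$ is an irreducible Fourier sheaf. By Theorem~\ref{thm:fourier}, $\cB_\nu$ is irreducible of rank $r_\nu$, is lisse on $\BBG_m$, and has slopes at most $1$ at $\infty$. Applying Theorem~\ref{thm:fourier}(iii) to $\cA_\nu$, and then to $\cB_\nu$ and the inverse transform, we find
\[
\cB_\nu(\infty)^{<1}\cong\cL_{\ov\omega}^{\oplus n_\nu},\qquad
\cB_\nu(0)\cong\mathbf 1^{\oplus(r_\nu-n_\nu)}\oplus\cL_{\ov\omega}^{\oplus n_\nu}.
\]
Here we use that an extension of $\cL_\eta^{\oplus m}$ by a trivial representation of $I_0$ is tame, and splits if $\eta\ne1$. Since $\omega^2\ne1$, it follows that $\cB'_\nu$ is an irreducible Fourier sheaf which is tame at $0$ with zero stalk there, and that $\cB_\nu'(\infty)^{<1}\cong\cL_{\ov\omega^2}^{\oplus n_\nu}$. Another application of Theorem~\ref{thm:fourier} shows that $\cC_\nu$ is irreducible of rank $r_\nu$, with
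\begin{equation}
\label{eqn:local}
\cC_\nu(0)\cong\mathbf 1^{\oplus(r_\nu-n_\nu)}\oplus\cL_{\omega^2}^{\oplus n_\nu}.
\end{equation}
Moreover, $\cC$ is $\iota$-pure of weight $2$ and $\chi_c(\ov\BBA^1,\cC)=0$.

Let $T$ be the open subset of $V\setminus\{0,\infty\}$ on which $\cC$ is lisse. Put $\tau=-\sum_{y\in\BBF_Q}\ov\omega(y)\psi(y)$, so that $|\tau|=Q^{1/2}$. We define $\cH$ to be $\cC\otimes\cL_{\ov\omega^2}$ on $T$, twisted by the constant sheaf on which Frobenius acts by $(\tau Q^{1/2})^{-1}$. It has rank $r$ and $\iota$-weight $0$.

(i). By \eqref{eqn:GOS}, the vanishing of $\chi_c(\ov\BBA^1,\cC)$ says that $\Sw_\infty(\cC)+\sum_{x\in\BBA^1(\ov k)}a_x(\cC)=r$. Both assertions follow.

(ii). Let $f$ be the trace function of $j_*\cV$ over $\BBF_{Q^i}$. The trace function of $\cC$ at $t$ is
\[
\sum_xf(x)\omega(x)\sum_y\ov\omega(y)\psi\big((x-t)y\big)=-\tau^i\sum_xf(x)\,\omega\big(x(x-t)\big),
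\]
by the Hasse--Davenport relation. We have $x(x-t)=-t^2(x/t)(1-x/t)$ and $\omega(-1)=1$. The points $x\notin V$ contribute $O(1)$ to the last sum, by Theorem~\ref{thm:weil}(i). This gives (ii).

(iii). By \eqref{eqn:local}, a generator $\sigma$ of the tame inertia group at $0$ acts semisimply on $\cH$ with eigenvalues $1$ and $\zeta$, where $\zeta$ is a primitive $M^{\rm th}$ root of unity. Since $r_\nu>n_\nu$, the eigenvalue $\zeta$ occurs on every geometrically irreducible constituent of $\cH$. Let $K$ be the fixed space of $\sigma$. The intersection of the translates $hK$, for $h\in\pi_1(\ov T)$, is a subrepresentation on which $\sigma$ acts trivially. Hence it is zero.

Now let $0<i<M$. The eigenvalues of $\sigma$ on $\cH^{\otimes i}$ are $1,\zeta,\ldots,\zeta^i$, and these are distinct. So the fixed space of $\sigma$ on $\cH^{\otimes i}$ is $K^{\otimes i}$. A geometrically invariant tensor therefore lies in
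\[
\bigcap_h(hK)^{\otimes i}=\Big(\bigcap_hhK\Big)^{\otimes i}=0.\qedhere
\]
\end{proof}

Part (iii) allows us to avoid any prescribed set of eigenvalues without knowing the monodromy group of $\cH$.

\begin{lem}
\label{lem:avoid}
Let $T$ and $\cH$ be as in Proposition~\ref{prop:convolution}, and let $b$ be the number of geometric points of $\BBP^1\setminus T$. Let $u_1,\ldots,u_n\in\Qlb$ be $\ell$-adic units of absolute value $1$. Suppose
\[
nr<M\qquad\text{and}\qquad Q+1-b>2^{nr}(b+r)\,Q^{1/2}.
\]
Then there is a $t\in T(\BBF_Q)$ such that none of the $u_\nu$ is an eigenvalue of $F_t$ on $\cH$.
\end{lem}

\begin{proof}
Let $\cW$ be the tensor product of $\cH$ with the constant sheaf of rank $n$ whose Frobenius eigenvalues are $u_1^{-1},\ldots,u_n^{-1}$. We need a point $t$ at which
\[
\Phi(t):=\det(1-F_t\mid\cW)=1+\sum_{i=1}^{nr}(-1)^i\Tr\big(F_t\mid{\textstyle\bigwedge^i}\cW\big)
\]
is non-zero. Let $1\le i\le nr$. Geometrically, $\bigwedge^i\cW$ is a direct summand of a sum of copies of $\cH^{\otimes i}$. By Proposition~\ref{prop:convolution}(iii) and Theorem~\ref{thm:weil}(ii), its $H^2_c$ vanishes. So does its $H^0_c$, as $T$ is affine. Its slopes at a point $x$ are at most $\Sw_x(\cH)$, so \eqref{eqn:GOS} gives
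\[
\dim H^1_c\big(\ov T,{\textstyle\bigwedge^i}\cW\big)\le\binom{nr}{i}(b+r).
\]
The trace formula and Theorem~\ref{thm:weil}(i) now yield
\[
\Big|\sum_{t\in T(\BBF_Q)}\Phi(t)-|T(\BBF_Q)|\Big|\le2^{nr}(b+r)\,Q^{1/2}.
\]
Since $|T(\BBF_Q)|\ge Q+1-b$, the sum is non-zero.
\end{proof}

\section{Proofs of Theorems~\ref{thm:main} and \ref{thm:residual}}
\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\Lambda$ be a lattice in $\cF_\lambda$. The kernel of $\Lambda\to\Lambda_{\pig}/(\Lambda_{\pig})_\tors$ is $\Lambda'=\Lambda\cap\cF'_\lambda$, so $(\Lambda_{\pig})_\tors$ is a quotient of $\Lambda'_{\pig}$. By Lemma~\ref{lem:split} we may therefore assume that $\cF=\cF'\ne0$. Then $\Lambda_{\pig}$ is finite for every lattice $\Lambda$.

\smallskip
\emph{Step 1: the field and the character.} Choose two distinct primes $p_1,p_2\in\{3,5,7\}\setminus\{p\}$. Let $M=p_1^ip_2$, with $i\ge1$ least such that $M>5nc$. Then $M\le35nc$. As $M$ is not a prime power, $\zeta-1$ is a unit in $\BBZ[\zeta]$ for a primitive $M^{\rm th}$ root of unity $\zeta$. Let $m$ be the least multiple of $|(\BBZ/M\BBZ)^*|$ with $m\ge20nc$, and put $Q=q^m$. Then
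\begin{equation}
\label{eqn:Q}
M\mid Q-1,\qquad 2^{20nc}\le Q\le q^{55nc}.
\end{equation}
Put $E'=E(\zeta)$ and fix a character $\omega\colon\BBF_Q^*\to E'^*$ of order $M$. For each $\lambda$ we fix an $E$-embedding of $E'$ in $\ov E_\lambda$. From now on we work over $\BBF_Q$.

\smallskip
\emph{Step 2: the twists.} By \eqref{eqn:Q} and the Weil bound there is a point $x_0\in U(\BBF_Q)$. Let $\alpha_1,\ldots,\alpha_n$ be the eigenvalues of $F_{x_0}$ on $\cF$. By Riemann--Roch there is a non-constant function with polar divisor at most $(g+1)x_0$. Extracting $p^{\rm th}$ roots if necessary, we obtain a separable morphism $\varphi\colon C\to\BBP^1$ of degree $e\le g+1$. It has at most $2g-2+2e\le4g$ branch points. Let $V$ be the complement in $\BBP^1$ of the branch points and of $\varphi(C\setminus U)$. Then $\BBP^1\setminus V$ has at most $4g+s$ geometric points, and after a change of coordinate we have $0,\infty\in V$.

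For $t\in V(\BBF_Q)\setminus\{0,\infty\}$, let $\cG_t$ be the pullback of $\cL_\omega$ under $x\mapsto(x/t)(1-x/t)$. It is lisse on $W_t:=\BBP^1\setminus\{0,t,\infty\}$, with tame local monodromy of order $M$ at each of the three missing points. The space $H^1_c(\ov W_t,\cG_t)$ is one-dimensional, and Frobenius acts on it by the Jacobi sum
\[
\gamma:=-\sum_{y\in\BBF_Q}\omega\big(y(1-y)\big).
\]
All conjugates of $\gamma$ have absolute value $Q^{1/2}$. Put $U_t=U\cap\varphi^{-1}(W_t)$.

Let $\cO$ be the valuation ring of a finite extension of $E_\lambda$ containing $\zeta$. For a lisse $\cO$-sheaf $\cA$ on $U$, possibly with torsion, we have $H^0_c(\ov U_t,\cA\otimes\varphi^*\cG_t)=0$ because $U_t$ is affine. We also have $H^2_c(\ov U_t,\cA\otimes\varphi^*\cG_t)=0$, because some inertia element at a point above $t$ acts as the scalar $\zeta$, and $\zeta-1$ is a unit. Hence
\[
H_t(\cA):=H^1_c(\ov U_t,\cA\otimes\varphi^*\cG_t)
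\]
is an exact functor of $\cA$. In particular, it takes torsion-free sheaves to free $\cO$-modules. If $\Lambda$ is a lattice in $\cF_\lambda$, then by \eqref{eqn:GOS}
\begin{equation}
\label{eqn:rank}
\rk H_t(\Lambda)=3ne-\chi_c(\ov U,\cF_\lambda)\le n(5g+s+1)+\Sw(\cF)\le5c.
\end{equation}

Let $\beta_1,\beta_2,\ldots$ be the Frobenius eigenvalues on $H_t(\Lambda)$. The polynomial $\prod_i(1-\beta_iT)$ is the $L$-function of $\cF_\lambda\otimes\varphi^*\cG_t$ on $U_t$. So it has coefficients in $\cO_{E'}$ and depends on neither $\lambda$ nor $\Lambda$. Thus
\[
R_t:=\prod_{i,\nu}(\beta_i-\gamma\alpha_\nu)
\]
is an element of $\cO_{E'}$ which is independent of $\lambda$. By Theorem~\ref{thm:weil}(i) and \eqref{eqn:rank},
\begin{equation}
\label{eqn:size}
\|R_t\|\le\big(2Q^{(w+1)/2}\big)^{5nc}\le Q^{5nc(w+1)}.
\end{equation}

\smallskip
\emph{Step 3: $R_t\in\Fitt(\Lambda_{\pig})$ for every $t$ and every lattice $\Lambda$.} We may enlarge $\cO$ so that it contains $\zeta$. Put $A=\Lambda_{\pig}$. This is a geometrically constant sheaf, so it is a finite $\cO$-module with a Frobenius operator $F_A$. As $A$ is a quotient of the stalk of $\Lambda$ at $x_0$, the polynomial $\prod_\nu(T-\alpha_\nu)$ kills $F_A$. By exactness we have a Frobenius-equivariant surjection
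\[
H_t(\Lambda)\longrightarrow H_t(A)=A\otimes_\cO H_t(\cO).
\]
After inverting $\ell$, the trace map makes $\cG_t$ a direct summand of $\varphi_*\varphi^*\cG_t$ on $W_t$. So $H^1_c(\ov W_t,\cG_t)$ is a quotient of the first compactly supported cohomology of $\varphi^*\cG_t$ on $\varphi^{-1}(\ov W_t)$, which is in turn a quotient of $H_t(\cO)[1/\ell]$. Hence $H_t(\cO)$ has a free quotient of rank one on which Frobenius acts by $\gamma$.

We obtain a surjection $H_t(\Lambda)\to A$ which carries the Frobenius $F$ of $H_t(\Lambda)$ to $\gamma F_A$. Therefore $A$ is a quotient of the cokernel of the endomorphism $\prod_\nu(F-\gamma\alpha_\nu)$ of the free module $H_t(\Lambda)$. This endomorphism has determinant $R_t$, so $R_t\in\Fitt(A)$.

\smallskip
\emph{Step 4: $R_t\ne0$ for some $t$.} Fix one $\lambda$. Let $\cV$ be the restriction of $\varphi_*\cF_\lambda$ to $V$, twisted by the constant sheaf with Frobenius $Q^{-w/2}$. It is lisse of rank $ne$ and $\iota$-pure of weight $0$. It has no geometric invariants, since $\cF_\lambda$ has none. Let $T$, $\cH$ and $r$ be as in Proposition~\ref{prop:convolution}. By \eqref{eqn:GOS} on $\BBP^1$ and \eqref{eqn:rank},
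\[
r=3ne-\chi(\ov C,j_*\cF_\lambda)\le3ne-\chi_c(\ov U,\cF_\lambda)\le5c.
\]
So $nr<M$, and the number $b$ in Lemma~\ref{lem:avoid} satisfies $b\le4g+s+2+r\le9c$. By \eqref{eqn:Q} we have $Q^{1/2}\ge2^{10nc}\ge24c\cdot2^{5nc}$, which implies the second hypothesis of that lemma. We apply it to the numbers $u_\nu=\gamma\alpha_\nu Q^{-(w+1)/2}$, and obtain a point $t\in T(\BBF_Q)$.

The trace formula and Proposition~\ref{prop:convolution}(ii) give
\[
\sum_i\beta_i^a-Q^{a(w+1)/2}\Tr(F_t^a\mid\cH)=O(Q^{aw/2})\qquad\text{as } a\to\infty.
\]
Hence every $\beta_i$ with $|\beta_i|>Q^{w/2}$ is $Q^{(w+1)/2}$ times an eigenvalue of $F_t$ on $\cH$. Since $|\gamma\alpha_\nu|=Q^{(w+1)/2}$, our choice of $t$ shows that no $\beta_i$ equals any $\gamma\alpha_\nu$. Thus $R_t\ne0$.

\smallskip
Finally, let $R$ be the norm of this $R_t$ from $E'$ to $E$. It is a non-zero multiple of $R_t$ in $\cO_{E'}$, so it lies in all the Fitting ideals, by Step 3. Since $[E':E]\le35nc$, it follows from \eqref{eqn:Q} and \eqref{eqn:size} that
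\[
\log_q\|R\|\le35nc\cdot55nc\cdot5nc(w+1)\le10^4(w+1)n^3c^3.\qedhere
\]
\end{proof}

\begin{ex}
\label{ex:legendre}
The bound in Theorem~\ref{thm:main} has to be at least exponential in the rank. Let $p$ be odd and let $\cF$ be the sum of $m$ copies of the $H^1$ of the Legendre family over $\BBP^1\setminus\{0,1,\infty\}$. Then $\cF$ has no geometric invariants, but the $2$-torsion of the family is constant. So $R$ is divisible by $4^m$.
\end{ex}

\begin{cor}
\label{cor:factors}
Let $R$ be as in Theorem~\ref{thm:main}, let $\lambda\nmid R$ and let $\Lambda$ be a lattice in $\cF_\lambda$. Then the multiplicity of the trivial $\pig$-module as a composition factor of $\ov\Lambda$ is $\dim\cF^0_\lambda$.
\end{cor}

\begin{proof}
By the Brauer--Nesbitt theorem we may assume that $\Lambda=\Lambda^0\oplus\Lambda'$, with $\Lambda^0$ in $\cF_\lambda^0$ and $\Lambda'$ in $\cF_\lambda'$. Suppose $\ov\Lambda{}'$ has a trivial composition factor for $\pig$. By Clifford's theorem, $\pig$ acts trivially on some composition factor for $\pi$. This factor is a quotient of a $\pi$-stable sublattice $\Lambda''\subseteq\Lambda'$. Then the coinvariants of $\Lambda^0\oplus\Lambda''$ have non-zero torsion, contrary to Theorem~\ref{thm:main}.
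\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:residual}]
Let $\cE=\cF\otimes\cF^\vee(-w)$. Its Frobenius eigenvalues have the form $\alpha\ov{\alpha'}$, where $\alpha$ and $\alpha'$ are eigenvalues for $\cF$. So $\cE$ is an $E$-integral compatible system of rank $n^2$ and weight $2w$. We have $\Sw(\cE)\le2n\Sw(\cF)$, so $c(\cE)\le2nc$. Let $R$ be the element given by Theorem~\ref{thm:main} for $\cE$. Then $\log_q\|R\|\le8\cdot10^4(2w+1)n^9c^3$, as required.

Let $\lambda\nmid R$. The assertions are unaffected by enlarging $\cO$, so we may assume that the irreducible constituents of $\Lambda[1/\ell]$ and $\ov\Lambda$ under $\pig$ are absolutely irreducible. Write $\Lambda[1/\ell]=\bigoplus_iV_i^{\oplus m_i}$ with the $V_i$ irreducible and pairwise non-isomorphic. Choose $\pig$-stable lattices $\Lambda_i\subseteq V_i$, and let $d_{ij}$ be the multiplicity in $\ov\Lambda_i$ of the $j^{\rm th}$ irreducible modular representation. The dimension of the endomorphism algebra of the semisimplification of $\ov\Lambda$ is at most the number of trivial composition factors of $\ov\Lambda\otimes\ov\Lambda{}^\vee$. So Corollary~\ref{cor:factors} for $\cE$ gives
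\[
\sum_j\Big(\sum_im_id_{ij}\Big)^2\le\sum_im_i^2.
\]
This forces the $\ov\Lambda_i$ to be irreducible and pairwise non-isomorphic. By the density theorem and Nakayama's lemma, $\cO[\pig]$ maps onto $\prod_i\End(\Lambda_i)$. This product is therefore the image of $\cO[\pig]$ in $\End(\Lambda)$. Part (i) follows, and so does part (ii) for $\pig$.

Suppose $\pi$ acts absolutely irreducibly. Since $\pi/\pig$ is procyclic, Clifford theory shows that all $m_i$ equal $1$ and that $\pi$ permutes the $V_i$ transitively. Then $\ov\Lambda\cong\bigoplus_i\ov\Lambda_i$ is multiplicity-free for $\pig$ and $\pi$ permutes the summands transitively. So $\ov\Lambda$ is absolutely irreducible for $\pi$.
\end{proof}

\section{Torsion and the hard Lefschetz theorem}
\label{sec:torsion}

Let $X$, $d$ and $B$ be as in Theorem~\ref{thm:gabber}, and put $D=\deg X$. Note that $D\le B$ and $3\le d+1\le B$. We omit Tate twists in this section.

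By \cite[Thm.~1]{ballico}, a smooth geometrically connected projective variety of dimension $i$ and degree $D$ has a transversal hyperplane over any finite field of definition with at least $D(D-1)^i$ elements. As $D^{d+1}\le2^{B^2}$, over the field with $q':=q^{B^2}$ elements there is a chain of transversal hyperplane sections
\[
X=X_d\supset X_{d-1}\supset\cdots\supset X_0.
\]
Fix $2\le i\le d$, and write $Y=X_{i-1}$ and $Z=X_{i-2}$. The two hyperplanes which cut out $Z$ in $X_i$ span a pencil with base locus $Z$. Let $f\colon\widetilde X\to\BBP^1$ be the resulting morphism from the blow-up of $X_i$ along $Z$. One of its fibres is $Y$. Let $U\subseteq\BBP^1$ be the open set over which $f$ is smooth. By Deligne's theorem, the sheaves $\cF_\ell={\rm R}^{i-1}f_*\BBQ_\ell|_U$ form a $\BBQ$-integral compatible system $\cF$ of weight $i-1$ and rank $n\le B$. The pencil need not be a Lefschetz pencil.

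\begin{lem}
\label{lem:pencil}
We have $c(\cF)\le6B^2$, and restriction identifies $H^{i-1}(\ov X_i,\BBQ_\ell)$ with the space of $\pig$-invariants in $H^{i-1}(\ov Y,\BBQ_\ell)$.
\end{lem}

\begin{proof}
Each member of the pencil is smooth along its ample divisor $Z$, so it has finitely many singular points. Thus the section $df$ of $\Omega_{\widetilde X}\otimes f^*\cO(2)$ has a finite zero scheme. Its length is the top Chern number of this bundle, which is
\[
(-1)^i\big(\chi(\widetilde X)-2\chi(Y)\big)=(-1)^i\big(\chi(X_i)+\chi(Z)-2\chi(Y)\big).
\]
Hence $s\le4B$.

The map ${\rm R}^{i-1}f_*\BBQ_\ell\to j_*\cF_\ell$ has punctual kernel and cokernel, so it is surjective on $H^1$. By the Leray spectral sequence, $\dim H^1(\ov\BBP^1,j_*\cF_\ell)\le b_i(\widetilde X)=b_i(X_i)+b_{i-2}(Z)\le2B$. Now \eqref{eqn:GOS} gives $\Sw(\cF)\le2n+2B\le4B$. So $c(\cF)\le B(4B+1)+4B\le6B^2$.

By the global invariant cycle theorem \cite[6.2.12]{deligne}, the invariants are the image of
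\[
H^{i-1}(\ov X_i,\BBQ_\ell)\oplus H^{i-3}(\ov Z,\BBQ_\ell),
\]
the cohomology of the blow-up in degree $i-1$. The second summand maps by the Gysin map of $Z\subset Y$, up to sign. By weak Lefschetz its classes are restricted from $X_i$, so its image lies in that of the first summand. Restriction is injective on the first summand, again by weak Lefschetz.
\end{proof}

Let $R_i$ be the absolute value of the integer given by Theorem~\ref{thm:main} for $\cF$, with $R_i=1$ if $n=0$. By Lemma~\ref{lem:pencil},
\begin{equation}
\label{eqn:Ri}
\log_qR_i\le B^2\cdot10^4\cdot B\cdot(6B^3)^3=2160000\,B^{12}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:gabber}]
Put $R=DR_2\cdots R_d$. By \eqref{eqn:Ri} we have $R\le q^{10^7B^{13}}$. Fix $\ell\ne p$.

(i). Write $t_j(X_i)$ for the order of $H^j(\ov X_i,\BBZ_\ell)_\tors$. It is the index in $H^{j-1}(\ov X_i,\BBQ_\ell/\BBZ_\ell)$ of the maximal divisible subgroup. We show by induction on $i$ that $t_j(X_i)$ divides $R_2\cdots R_i$ for all $j$. Curves have no torsion, so let $i\ge2$ and use the notation above. Poincar\'e duality gives $t_j(X_i)=t_{2i+1-j}(X_i)$, so we may assume $j\le i$. For $j<i$, weak Lefschetz gives $t_j(X_i)=t_j(Y)$. It remains to treat $j=i$.

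Let $\Lambda$ be the quotient of $H^{i-1}(\ov Y,\BBZ_\ell)$ by its torsion. This is a lattice in $\cF_\ell$. Put
\[
I:=H^{i-1}(\ov Y,\BBQ_\ell/\BBZ_\ell)^{\pig},\qquad I_0:=(\Lambda\otimes\BBQ_\ell/\BBZ_\ell)^{\pig}.
\]
Then $I_0$ is a subgroup of $I$ whose index divides $t_i(Y)$. By weak Lefschetz, $H^{i-1}(\ov X_i,\BBQ_\ell/\BBZ_\ell)$ embeds in $I$. All three groups have the same corank, by Lemma~\ref{lem:pencil}, so they have the same maximal divisible subgroup $I_{\rm div}$. Thus $t_i(X_i)$ divides $(I_0:I_{\rm div})\,t_i(Y)$.

By Poincar\'e duality, $\Lambda\cong\Lambda^\vee$ as $\pig$-modules. So $I_0$ is the Pontryagin dual of $\Lambda_{\pig}$, and $(I_0:I_{\rm div})$ is the order of $(\Lambda_{\pig})_\tors$. This divides $R_i$, by Theorem~\ref{thm:main}, which completes the induction.

(ii). Suppose $\ell\nmid R$. By the proof of (i), all the $X_i$ have torsion-free cohomology. Let $h$ be the hyperplane class. We prove the assertion for $X_i$ by induction on $i$. For $i=1$ it holds because $\ell\nmid D$. Let $i\ge2$. For $j\ge2$, multiplication by $h^j$ on $H^{i-j}(\ov X_i,\BBZ_\ell)$ is the composite of restriction to $Y$, multiplication by $h^{j-1}$ on $Y$, and the Gysin map. These are isomorphisms, by weak Lefschetz and induction.

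Now let $j=1$. Put $\Lambda^0=\Lambda\cap\cF_\ell^0$ and $\Lambda'=\Lambda\cap\cF'_\ell$. The module $\Lambda/(\Lambda^0\oplus\Lambda')$ is a quotient of $\Lambda/\Lambda'$, so $\pig$ acts trivially on it. It is also a quotient of $\Lambda/\Lambda^0$, which is a lattice in $\cF'_\ell$. Theorem~\ref{thm:main}, applied to $\Lambda^0\oplus\Lambda/\Lambda^0$, shows that it is zero. So $\Lambda=\Lambda^0\oplus\Lambda'$. This decomposition is orthogonal for the intersection pairing, which is therefore perfect on $\Lambda^0$.

The restriction map $H^{i-1}(\ov X_i,\BBZ_\ell)\to\Lambda$ is injective modulo $\ell$, so its image is $\Lambda^0$ by Lemma~\ref{lem:pencil}. Hence the pairing $(x,y)\mapsto h\cdot x\cdot y$ on $H^{i-1}(\ov X_i,\BBZ_\ell)$ is perfect. By Poincar\'e duality, this is the assertion for $j=1$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:small}]
The integer $R$ has at most $\log_2R$ prime factors. By Chebyshev's estimate, some prime $\ell=O(\log(pR))$ does not divide $pR$. For the last assertion, compute an upper bound $R^+$ for $R$, using \cite{katz:betti} to bound $B$. The groups $H^j(\ov X,\BBZ/\ell^a\BBZ)$ are computable by \cite{MO}. If $\ell^a>R^+$, then they determine the groups $H^j(\ov X,\BBZ_\ell)$, by the universal coefficient theorem. Do this for each prime $\ell\le R^+$ with $\ell\ne p$, and for one further prime. For all the remaining $\ell$ the groups are free, and their ranks do not depend on $\ell$.
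\end{proof}

\section{Maximality of geometric monodromy}
\label{sec:maximal}

As in \cite{larsen} and \cite{CHT}, we compare the Zariski closure of the monodromy group with Nori's envelope of its reduction. Let $\ell\ge n$. For a unipotent $u\in\GL_n(\BBF_\ell)$, the truncated exponential and logarithm define a one-parameter group $t\mapsto u^t=\exp(t\log u)$. For $H\subseteq\GL_n(\BBF_\ell)$, let $H^+$ be the subgroup generated by the unipotent elements of $H$.

\begin{thm}[{\cite[Thms.~A and B]{nori}}]
\label{thm:nori}
Suppose $\ell$ is large enough in terms of $n$. Let $H\subseteq\GL_n(\BBF_\ell)$, and let $S$ be the algebraic group generated by the groups $t\mapsto u^t$ for $u\in H$ unipotent. Then $S(\BBF_\ell)^+=H^+$, and $\Lie S$ is spanned by the elements $\log u$.
\end{thm}

By Jordan's theorem there is an integer $J=J(n)$ such that every finite subgroup of $\GL_{n^2}(\BBC)$ has an abelian subgroup of index at most $J$.

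\begin{prop}
\label{prop:hyperspecial}
Suppose $\ell$ is large enough in terms of $n$. Let $\Lambda=\BBZ_\ell^n$ and let $\Gamma\subseteq\GL(\Lambda)$ be a closed subgroup whose Zariski closure $G$ has semisimple identity component. Suppose the image of $\BBZ_\ell[\Gamma]$ in $\End\big(\End(\Lambda)^{\otimes J}\big)$ is a separable algebra. Then $\Gamma^{\rm sc}$ is hyperspecial.
\end{prop}

\begin{proof}
Quotients of separable algebras are separable. So $\BBZ_\ell[\Gamma]$ has separable image on every subquotient of $\End(\Lambda)^{\otimes i}[1/\ell]$ with $i\le J$. This applies to $\Lie G$, and to $\Lambda$ itself in the following weaker form: $\End(\ov\Lambda)$ is a semisimple $\Gamma$-module. Let $\fg=\Lie G\cap\End(\Lambda)$, so that $\ov\fg=\fg/\ell\fg$ embeds in $\End(\ov\Lambda)$.

Let $u\in\Gamma$ have unipotent reduction $\ov u$. As $\ell>2n$ and $(u-1)^n\equiv0$ modulo $\ell$, the series $\log u$ converges to an element of $\End(\Lambda)$ with reduction $\log\ov u$. Also $u^t=\exp(t\log u)$ is a convergent power series in $t\in\BBZ_\ell$. Its values lie in $G^\circ$ for all $t$ near $0$, hence for all $t$. So $u\in G^\circ$ and $\log u\in\fg$. Let $\fs\subseteq\ov\fg$ be the span of these elements $\log\ov u$. We claim that $\fs=\ov\fg$.

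Over $\Qlb$, the $\Gamma$-module $\Lie G$ is multiplicity-free, because distinct minimal $G$-stable ideals have distinct annihilators. Since $\Gamma$ acts on $\fg$ through a separable algebra, the submodule $\fs$ is cut out by a central idempotent. So $\fg=\fg_1\oplus\fh$, where $\fg_1$ and $\fh$ are $\Gamma$-stable ideals and $\ov\fg_1=\fs$. Suppose $\fh\ne0$. Each $\Ad(\ov u)=\exp(\ad\log\ov u)$ acts trivially on $\ov\fh$, so the image of $\Gamma$ in $\GL(\ov\fh)$ has order prime to $\ell$. By the Schur--Zassenhaus theorem, the image of $\Gamma$ in $\GL(\fh)$ is a semidirect product $P\rtimes\Delta$, with $P$ a pro-$\ell$ group and $\Delta$ finite.

Choose an abelian subgroup of $\Delta$ of index $i\le J$, a common eigenvector $v\in\fh\otimes\Qlb$ for it, and left coset representatives $\delta_1,\ldots,\delta_i$. The product $(\delta_1v)\cdots(\delta_iv)$ spans a $\Delta$-stable line in $\Sym^i(\fh\otimes\Qlb)$. Let $\fA$ be the image of $\BBZ_\ell[\Gamma]$ acting on this space. The algebra $\fA/\ell\fA$ is semisimple, so the normal pro-$\ell$ subgroup $P$ maps to $1$ in it. By Nakayama's lemma, $\fA$ is spanned by $\Delta$. Thus the line is stable under $\Gamma$, and hence under $G$. By unique factorisation, the connected group $G^\circ$ stabilises the line spanned by $v$. This line is then an ideal in a semisimple Lie algebra, which is absurd. This proves the claim.

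Let $S$ be the group attached by Theorem~\ref{thm:nori} to the reduction $\ov\Gamma$, so that $\Lie S=\ov\fg$. The normal subgroup $\ov\Gamma{}^+$ acts semisimply on $\End(\ov\Lambda)$. For large $\ell$ it has the same invariant subspaces there as $S$, since $\Ad(\ov u^t)$ is a polynomial in $t$ of degree less than $\ell$. So the unipotent radical of $S$ acts trivially on $\End(\ov\Lambda)$, and is therefore trivial. Being generated by unipotent one-parameter groups, $S$ is semisimple. Its rank is less than $n$, so for large $\ell$ the Killing form of $\Lie S$ is non-degenerate. Thus the Killing form of $\fg$ is perfect. By \cite{vasiu}, a Lie algebra with perfect Killing form is the Lie algebra of the adjoint semisimple group scheme $\sG=\Aut(\fg)^\circ$. The fibres of $\sG$ are the adjoint groups of $G^\circ$ and $S$.

Let $\Gamma^{\rm ad}\subseteq\sG(\BBZ_\ell)$ be the image of $\Gamma\cap G^\circ$. For $u$ as above and $a\ge1$, we have
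\[
\Ad(u^{\ell^a})\equiv1+\ell^a\ad(\log u)\pmod{\ell^{a+1}}.
\]
Since $\fs=\ov\fg$, the closed group $\Gamma^{\rm ad}$ contains the kernel of $\sG(\BBZ_\ell)\to\sG(\BBF_\ell)$. Its reduction contains the image of $\ov\Gamma{}^+=S(\BBF_\ell)^+$, which is the image of $\sG^{\rm sc}(\BBF_\ell)$. So $\Gamma^{\rm ad}$ contains the image of $\sG^{\rm sc}(\BBZ_\ell)$. As $\sG^{\rm sc}\to\sG$ is finite, it follows that $\Gamma^{\rm sc}=\sG^{\rm sc}(\BBZ_\ell)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:maximal}]
Apply Theorem~\ref{thm:residual} to the system $\big(\cF\otimes\cF^\vee(-w)\big)^{\otimes J}$. It has rank $n^{2J}$ and weight $2Jw$, and its invariant $c$ is at most $2Jn^{2J-1}c(\cF)$. Multiply the absolute value of the resulting integer by the primes that are too small for Proposition~\ref{prop:hyperspecial}. We obtain $R\le q^{\kappa(n)(w+1)c^3}$ for a suitable $\kappa(n)$. For $\ell\nmid R$, the hypotheses of Proposition~\ref{prop:hyperspecial} hold for $\Gamma_\ell$, by Theorems~\ref{thm:weil}(ii) and \ref{thm:residual}(i).
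\end{proof}

\begin{rem}
\label{rem:numberfields}
Theorem~\ref{thm:main} depends on the cohomology of the geometric curve $\ov U$. It gives no information about Larsen's maximality conjecture over number fields.
\end{rem}

\end{document}
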